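# The crystalline comparison theorem without good reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the crystalline comparison theorem with coefficients to formal models with arbitrary singularities. The local system need only be crystalline over a smooth open part of the model. We show that its $F$-isocrystal is overconvergent, and that every de Rham class vanishing on the tube of the remaining locus is crystalline. This gives the full comparison isomorphism in a range of degrees that is optimal in general.

## 1. Introduction

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with perfect residue field $k$ and uniformizer $\pi$. Put $W=W(k)$, $K_0=W[1/p]$ and $C=\widehat{\overline K}$. A *model* is a flat separated formal scheme topologically of finite type over $\mathcal O_K$. A *local system* is $L=\mathbb T[1/p]$ with $\mathbb T$ a lisse $\mathbb Z_p$-sheaf.

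### Previous results

Let $\mathfrak X$ be smooth and proper with generic fibre $X$, and let $L$ be crystalline with $F$-isocrystal $\mathcal E$. The comparison theorem is an isomorphism
$$H^i(X_C,L)\otimes B_{\rm cris}\cong H^i_{\rm cris}(\mathfrak X_k,\mathcal E)\otimes B_{\rm cris}.\tag{1}$$
Following Faltings [Fa], Andreatta and Iovita proved it for schemes defined over $W$ [AI13, Theorems 1.4, 1.5]. Tan and Tong [TT] treated formal schemes over $W$. Guo and Reinecke [GR] treated smooth proper formal schemes, and families of them, over any $\mathcal O_K$. There is a parallel theory for semistable models [AI12, DDY]. All these results restrict the singularities of the whole model.

For models with arbitrary singularities, the results I know have constant coefficients.

- Wu [Wu] constructed a specialization map from the rigid cohomology of the special fibre of a proper scheme to $D_{\rm cris}$.
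- Grosse-Klönne [GK] studied de Rham vanishing cycles.
- Kubrak and Prikhodko [KP, Theorem 5.1] considered a proper Cohen–Macaulay scheme that is smooth outside a subset of codimension $d$ in the special fibre. They proved that $H^i(X_C,\mathbb Q_p)$ is crystalline for $i\le d-2$, and asked whether this is sharp.

Du's relative monodromy theorem [Du] makes a de Rham local system semistable after an étale covering and an extension of $K$. We do not use it.

### New results

Let $\mathfrak X$ be any model, with generic fibre $X$. Let $\mathfrak U\subset\mathfrak X$ be an open subset smooth over $\mathcal O_K$, with fibres $U$ and $U_k$. Put $Z=\mathfrak X_k\smallsetminus U_k$, and let $]Z[\,\subset X$ be its tube.

**Theorem A.** *Let $L$ be a local system on a strict neighbourhood of $U$ in $X$. Suppose $L|_U$ is crystalline, with convergent $F$-isocrystal $\mathcal E$ on $U_k/K_0$. Then $\mathcal E$ comes from an $F$-isocrystal $\mathcal E^\dagger$ overconvergent along $Z$. The realization of $\mathcal E^\dagger\otimes K$ near $U$ is $E=D_{\rm dR}(L)$.*

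Choosing a compactification, one can apply this to any local system on the algebraic generic fibre of a smooth separated $\mathcal O_K$-scheme of finite type that is crystalline on the formal completion.

If $\mathfrak X$ is proper, $X$ is smooth and $L$ is de Rham on $X$, the definition of rigid cohomology now gives an exact sequence
$$\cdots\to K\otimes_{K_0}H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)\xrightarrow{\ \iota\ }H^i_{\rm dR}(X,E)\to H^i_{\rm dR}(]Z[,E)\to\cdots\tag{2}$$
By [Sc, Theorem 8.4], the middle term is $D_{\rm dR}(V^i)$, where $V^i=H^i(X_C,L)$.

**Theorem B.** *Let $\mathfrak X$ be proper with $X$ smooth. Let $L$ be de Rham on $X$ and crystalline on $U$. For every $i$, the map $\iota$ restricts to a Frobenius-equivariant map*
$${\rm sp}\colon H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)\to D_{\rm cris}(V^i).$$
*In particular, every class in $H^i_{\rm dR}(X,E)$ that vanishes on $]Z[$ lies in $K\otimes_{K_0} D_{\rm cris}(V^i)$.*

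The de Rham hypothesis is automatic if $U$ meets every component of $X$ [LZ]. The next theorem also allows open varieties with no good compactification.

**Theorem C.** *Let $\mathfrak X$ be proper, with $X$ of pure dimension $n$ and possibly singular. Put $s=\dim Z$, with $\dim\emptyset=-\infty$, and assume $s<n$. Let $X^\circ\subset X$ be a smooth Zariski open subset containing $U$. Let $L$ be a local system on $X^\circ$ that is crystalline on $U$.*

1. *For $i>n+s$, the representation $H^i_c(X^\circ_C,L)$ is crystalline. There is a Frobenius-equivariant surjection from $H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)$ onto its $D_{\rm cris}$. For $i>n+s+1$ this is bijective and gives an isomorphism*
$$H^i_c(X^\circ_C,L)\otimes B_{\rm cris}\cong H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)\otimes B_{\rm cris}$$
*compatible with $G_K$, Frobenius and the filtered de Rham comparison.*
2. *For $i<n-s$, the representation $H^i(X^\circ_C,L)$ is crystalline. Its $D_{\rm cris}$ embeds Frobenius-equivariantly in $H^i_{\rm rig}(U_k,\mathcal E^\dagger)$, and the embedding is bijective for $i<n-s-1$.*

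For $Z=\emptyset$ this is (1) over an arbitrary $K$. Compared with the crystallinity theorem of [KP], part 2 allows coefficients, removes the Cohen–Macaulay and algebraicity hypotheses, and improves $d-2$ to $d-1$. Section 8 shows that $d-1$ is optimal in general, which answers their question. It also gives a version in families.

For projective models and constant coefficients, crystallinity in this range also follows from weak Lefschetz. To my knowledge, Theorems A and B are new even for projective models.

### Method

Membership in a crystalline period ring is detected by the growth of jets in $B_{\rm dR}^+$. We show that de Rham periods have at most exponential growth. Over $U$ they have arbitrarily small growth. A three-circles inequality then gives small growth on strict neighbourhoods of $U$, which suffices for classes with compact support.

The interpolation idea comes from the work of Kedlaya [Ke07, §3.5] and Shiho [Sh] on unipotent connections, also used in [Du]. Convergence of periods near classical points was studied by Shimizu [Shi]. Combining a Poincaré lemma with primitive comparison follows [Fa, AI13, Sc]. Period sheaves similar to those of §6 appear in [CLWYZ].

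## 2. Preliminaries

We normalize $|p|=1/p$. All radii lie in $p^{\mathbb Q}$. For isocrystals and rigid cohomology, including independence of the frame, we use [Be, LS].

### Neighbourhoods and charts

Blowing up $Z$ changes none of $X$, $U$, $]Z[$, the category of overconvergent isocrystals, or rigid cohomology. So, except when using $\dim Z$, we assume that $Z$ is the zero set of an invertible ideal containing $\pi$. Let $g$ denote a local generator. The sets
$$U_\mu=\{|g|\ge\mu\},\qquad |\pi|<\mu<1,$$
are cofinal among strict neighbourhoods of $U=U_1$. For $\mu$ near $1$, the space $U_\mu$ is smooth. Moreover $L$ is de Rham on it, since a local system on a smooth connected space that is de Rham at one classical point is de Rham [LZ].

A *chart* is an affine open of $\mathfrak X$ on which $g$ exists, together with a closed immersion over $W$ into a formal torus $P=\operatorname{Spf}W\langle T_j^{\pm1}\rangle$. Charts cover $\mathfrak X$, and products give charts on intersections. Let $F$ be the Frobenius lift $T_j\mapsto T_j^p$. Let $J\subset\mathcal O(P)$ be the ideal of the special fibre of the affine open, and lift $g$ to $P$. For $|\pi|\le\eta<\lambda\le1$ put
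$$P(\eta,\lambda)=\{|f|\le\eta\text{ for all }f\in J,\ \ |g|\ge\lambda\}\subset P_{K_0}.$$
This does not depend on the choice or the lift of $g$. Given $\eta$, an overconvergent isocrystal $\mathcal G$ has a realization $\mathcal G_P$ on $P(\eta,\lambda)$ for $\lambda$ near $1$. Its Taylor isomorphism is defined on pairs of points at distance at most $\eta$.

### Period rings

Let $S$ be the ring of an affinoid perfectoid object of $X_{C,\text{proét}}$, with unit ball $S^+$. Put
$$A(S)=A_{\inf}(S)\otimes_W\mathcal O_K,\qquad \varpi=[\pi^\flat],\qquad \xi=\pi-\varpi,\qquad \Lambda_l(S)=A(S)/\xi^l.$$
The sequence $(\pi,\xi)$ is regular, $\Lambda_1(S)=S^+$, and $\Lambda_l(S)$ is a $p$-complete lattice in $B^+_{\rm dR}(S)/{\rm Fil}^l$. The binomial formula gives
$$\varpi^{b+l}\in\pi^b\Lambda_l,\qquad \pi^{b+l}\in\varpi^b\Lambda_l\qquad(b\ge0).\tag{3}$$

For an integer $r\ge1$, let $B_r(S)$ be the ring of functions on $\{|p|^r\le|[p^\flat]|\le|p|^{1/r}\}\subset\operatorname{Spa}A_{\inf}(S)$. Put $B_{r,K}(S)=B_r(S)\otimes_{K_0}K$ and $B_r=B_r(C)$. We use the following standard facts [FF, KL].

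**(P1)** $B_r(S)$ is a uniform Banach ring, and $S\mapsto B_r(S)$ is a sheaf $\mathbb B_r$. Frobenius maps $\mathbb B_{pr}$ to $\mathbb B_r$. The $p$-adic completion $A_r(S)$ of $A(S)[\varpi^r/\pi,\pi^r/\varpi]$ is a ring of definition of $B_{r,K}(S)$.

**(P2)** The map $B_{r,K}(S)\to B^+_{\rm dR}(S)$ is injective. This can be checked at geometric points, where it is the map from a Dedekind domain to a completion.

**(P3)** On a quasi-compact separated space over $C$, $R\Gamma(L\otimes\mathbb B_r)$ is the completed base change of $R\Gamma(\mathbb T\otimes\mathbb A_{\inf})$ to $B_r$. Since $\varpi$ is invertible in $B_r$, primitive comparison [Sc, Theorem 5.1 and proof of Theorem 8.4] gives $H^i(X_C,L\otimes\mathbb B_r)=V^i\otimes B_r$ for $X$ smooth and proper.

**(P4)** If $x\in B:=\bigcap_rB_r$ satisfies $\varphi^ax=p^bx$ with $a\ge1$, then $x\in B^+_{\rm cris}$ [FF, §4.1].

### Evaluating isocrystals

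Over a chart, a choice of $p$-power roots of the $T_j$ in $S$ defines a *lift*
$$\sigma\colon\mathcal O(P)\to A_{\inf}(S),\qquad T_j\mapsto[T_j^\flat].$$
It satisfies $\sigma F^*=\varphi\sigma$. Choose $g^\flat\in S^{\flat+}$ reducing to $g$ in $S^+/\pi$, and put $\tilde g=[g^\flat]$.

Modulo $(p,\varpi)$, we have $\sigma(J)=0$ and $\sigma(g)=\tilde g$, and any two lifts agree. At a rank one point of $\operatorname{Spa}B_r(S)$ we have $|[a]|=|a(x)|^\kappa$ for some point $x$ of $S$ and some $\kappa\in[1/r,r]$. Put $\eta_r=|\pi|^{1/r}$. These observations give:

**(P5)** If $S$ lies over $U_\mu$ and $\mu^r>\eta_r$, then $\sigma$ maps $\operatorname{Spa}B_r(S)$ into $P(\eta_r,\mu^r)$. If $|g|=\mu$ on $S$, the image also lies in $\{|g|\le\mu^{1/r}\}$. Two lifts are at distance at most $\eta_r$.

Hence, for $\mu$ near $1$, the modules $\sigma^*\mathcal G_P$ glue by Taylor isomorphisms to a $\mathbb B_r$-module $\mathcal G(\mathbb B_r)$ on $U_{\mu,\text{proét}}$. Product charts show that it is independent of the chart. We have $(F^*\mathcal G)(\mathbb B_r)=\varphi^*\mathcal G(\mathbb B_{pr})$.

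Let $G$ be the realization of $\mathcal G\otimes K$ on $U_\mu$. The Taylor isomorphism between $\sigma$ and the structure map gives a horizontal isomorphism
$$\mathcal G(\mathbb B_r)\otimes_{\mathbb B_r}\mathcal O\mathbb B^+_{\rm dR}\cong G\otimes_{\mathcal O}\mathcal O\mathbb B^+_{\rm dR}.\tag{4}$$
The same constructions apply to isocrystals over $K$, using $\mathbb B_{r,K}$, and to convergent isocrystals, taking $\mu=1$.

That $L|_U$ is *crystalline* with $F$-isocrystal $\mathcal E$ means that there is a Frobenius-equivariant isomorphism $\mathcal E(\mathbb B_{\rm cris})\cong L\otimes\mathbb B_{\rm cris}$ on $U_{\text{proét}}$ [Fa; GR, §2]. By the Taylor isomorphism, $E|_U$ is then the realization of $\mathcal E\otimes K$, and this isomorphism induces the de Rham period isomorphism
$$\alpha\colon(E\otimes\mathcal O\mathbb B_{\rm dR})^{\nabla=0}\cong L\otimes\mathbb B_{\rm dR}.$$

For $p^m\ge r$, the map $\varphi^m$ sends $\mathbb B^+_{\rm cris}$ to $\mathbb B_r$, and $\varphi^m(t)=p^mt$. Pulling back by $\varphi^m$, we find $h$, independent of $r$, such that on $U$
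$$\alpha\big(\mathcal E(\mathbb B_r)\big)\subset t^{-h}L\otimes\mathbb B_r,\qquad \alpha^{-1}(L\otimes\mathbb B_r)\subset t^{-h}\mathcal E(\mathbb B_r),\tag{5}$$
compatibly with Frobenius.

## 3. Analytic continuation of periods

Say that $x\in B^+_{\rm dR}(S)$ has *growth $\delta$* if, for some $c$ and all $l$,
$$(\pi\varpi)^{\lceil\delta l\rceil+c}\,x\in\Lambda_l(S)\quad\text{modulo }{\rm Fil}^l.$$
Say that $x$ is *convergent* if $\pi^{Rl}x\in\Lambda_l(S)$ for some integer $R\ge0$ and all $l\ge1$.

**Lemma 3.1.** *(a) For $r\ge2$, elements of $B_{r,K}(S)$ have growth $1/(r-1)$.*

*(b) An element of growth $\delta<1/(r+1)$ lies in $B_{r,K}(S)$.*

*Proof.* (a) The product of $\varpi^r/\pi$ and $\pi^r/\varpi$ lies in $A(S)$. So their powers topologically span $A_r(S)$ over $A(S)$. By (3), their $j$-th powers lie in $\Lambda_l$ once $j\ge l/(r-1)$. The lower powers become integral after multiplication by $(\pi\varpi)^{\lceil l/(r-1)\rceil}$.

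(b) Put $a_l=\lceil\delta l\rceil+c$. Choose $x_l\in(\pi\varpi)^{-a_l}A(S)$ congruent to $x$ modulo ${\rm Fil}^l$. Then
$$x_{l+1}-x_l\in(\pi\varpi)^{-a_{l+1}}\xi^lA(S).$$
Now $\xi^{r+1}\in(\pi,\varpi)^{r+1}\subset\pi\varpi A_r(S)$, and $\delta<1/(r+1)$. So $(x_l)$ converges in $B_{r,K}(S)$, and its limit maps to $x$. ∎

Let $Y$ be a smooth affinoid over $K$, and let $g\in\mathcal O(Y)$ satisfy $|g|\le1$. Let $S$ be the ring of an affinoid perfectoid pro-finite-étale Galois cover of $Y$ that factors through $Y_C$. Write $S_\mu$ for the ring of its part $\{|g|\ge\mu\}$. The Shilov boundary of $Y$ is finite. Choose $N\ge1$ such that $|g|^N\le|\pi|$ at each of its points where $|g|<1$.

**Lemma 3.2.** *(a) If $f\in S^+$ and $|f|\le|\pi|^a$ on $\{|g|=1\}$, then $g^{Na}f\in\pi^aS^+$.*

*(b) If $y\in\Lambda_l(S)$ maps into $\pi^a\Lambda_l(S_1)$, then $\tilde g^{N(a+l)}y\in\pi^a\Lambda_l(S)$.*

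*(c) Let $m>N$ and $\mu\ge|\pi|^{1/m}$. An element of $B^+_{\rm dR}(S)/{\rm Fil}^l$ that vanishes over $S_1$ vanishes over $S_\mu$.*

*Proof.* (a) For $f\in\mathcal O(Y)$, check the inequality $|g^{Na}f|\le|\pi|^a$ at each Shilov point. For $f$ on a finite Galois cover, apply this to the $j$-th elementary symmetric function of the conjugates of $f$, with $ja$ in place of $a$. It follows that $g^{Na}f/\pi^a$ is integral over the unit ball of $\mathcal O(Y)$. The general case follows by approximation modulo $\pi^a$.

(b) The $(\pi,\xi)$-adic filtration of $A(S)/(\pi^a,\xi^l)$ has length at most $a+l$. Its associated graded module is free over $S^+/\pi$ on the monomials $\pi^i\xi^j$ with $i<a$ and $j<l$. The same holds for $S_1$. By (a), $g^N$ kills the kernel of $S^+/\pi\to S_1^+/\pi$. So each multiplication by $\tilde g^N$ moves the class of $y$ one step down the filtration.

(c) We may assume that the element $y$ lies in $\Lambda_l(S)$. Over $S_\mu$, the element $\tilde g^m$ divides $\varpi$. By (b) and (3), for every $a$ we have $y\in\pi^{a-b-l}\Lambda_l(S_\mu)$, where $b=\lceil N(a+l)/m\rceil$. Let $a\to\infty$. ∎

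We call (c) the *identity principle*. Its bound on $\mu$ depends neither on $l$ nor on the element.

**Proposition 3.3.** *Let $x\in B^+_{\rm dR}(S)$ be convergent, and suppose its restriction to $S_1$ lies in $B_{r+3,K}(S_1)$. Then its restriction to $S_\mu$ lies in $B_{r,K}(S_\mu)$ for some $\mu<1$.*

*Proof.* By Lemma 3.1(a), $(\pi\varpi)^{a_l}x\in\Lambda_l(S_1)$ with $a_l=\lceil l/(r+2)\rceil+c$. Apply Lemma 3.2(b) to $y=\pi^{Rl}(\pi\varpi)^{a_l}x$ and $a=Rl$. This gives
$$\tilde g^{N(R+1)l}(\pi\varpi)^{a_l}x\in\Lambda_l(S).$$
Take $\mu=|\pi|^{1/m}$ with $m\ge2$, so that $\tilde g^m$ divides $\varpi$ over $S_\mu$. There $x$ has growth
$$\frac1{r+2}+\frac{N(R+1)}m.$$
For large $m$ this is less than $1/(r+1)$. Apply Lemma 3.1(b). ∎

## 4. De Rham periods are convergent

Let $Y$ be a connected smooth affinoid over $K$. Its universal pro-finite-étale cover is affinoid perfectoid [Sc, proof of Proposition 4.8]. Let $S$ be its ring, $\Gamma$ its Galois group, and $\chi$ the cyclotomic character. For an integer $l$, $|l|$ denotes the $p$-adic absolute value.

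**Lemma 4.1.** *There is $c$ such that, for all $z\in S$ and all integers $l\ne0$,*
$$|z|\le c\,|l|^{-1}\sup_{\gamma\in\Gamma}|\chi(\gamma)^l\gamma z-z|.$$

*Proof.* We first treat $z\in C$ with the action of $G_{K'}$, where $K'\subset C$ is complete and discretely valued with algebraically closed residue field. After scaling, suppose the supremum is at most $1$. By Ax's theorem [Ax], $z$ is within a bounded distance of $K'_\infty=K'(\mu_{p^\infty})$. At the cost of a constant we may assume $z\in K'_\infty$.

For large $m$, let $\gamma_m$ generate $\operatorname{Gal}(K'_\infty/K'(\mu_{p^m}))$, and let $R_m$ be the normalized trace to $K'(\mu_{p^m})$. Tate [Ta, §3.1] gives $d\ge1$, independent of $m$, with
$$|x-R_mx|\le d\,|\gamma_mx-x|.$$
Fix $m$ with $|\chi(\gamma_m)-1|<\min(1/d,1/p)$, and consider the operator $\chi(\gamma_m)^l\gamma_m-1$. On $\ker R_m$ it multiplies norms by at least $1/d$. On the image of $R_m$ it is a scalar of absolute value $|l|\,|\chi(\gamma_m)-1|$. Since $R_m$ is bounded and commutes with it, the estimate follows.

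Now consider $Y$. By the reduced fibre theorem [BLR], there is a finite extension $K_1/K$ such that the unit ball of $\mathcal O(Y_{K_1})$ defines a model with geometrically reduced special fibre. The smooth points of this fibre are dense, and they lift over $K'=\widehat{K_1^{\rm nr}}$. So the points of $Y(K')$ compute the supremum norm on $\mathcal O(Y)$.

By characteristic polynomials and density, the $C$-points above $Y(K')$ compute the norm on $S$. Evaluation at such a point is equivariant for a homomorphism $G_{K'}\to\Gamma$ compatible with $\chi$. The first case applies at each point, with the same constant. ∎

Let $M$ be a finite projective $B_{r,K}(S)$-module with a semilinear $\Gamma$-action. Write $M$ as the image of an idempotent matrix $\Pi$, which gives coordinates on $M$. Call the action *bounded* if $\gamma$ acts by $x\mapsto A_\gamma\gamma(x)$ for a bounded family of matrices $A_\gamma$.

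**Proposition 4.2.** *Suppose the action is bounded. Suppose $M/\xi M$ has a finite $\Gamma$-stable filtration with graded pieces $E_j\otimes_{\mathcal O(Y)}S(w_j)$, where the $E_j$ are finite projective $\mathcal O(Y)$-modules and $w_j\in\mathbb Z$. Then every $x\in(M\otimes B^+_{\rm dR}(S))^\Gamma$ has convergent coordinates.*

*Proof.* Put $u=\xi/\pi^2$. Let $\Lambda'_l$ be the image of $A(S)[u]$ in $B^+_{\rm dR}(S)/{\rm Fil}^l$. It is a $\Gamma$-stable ring with $\Lambda_l\subset\Lambda'_l\subset\pi^{-2l}\Lambda_l$. Let $\|\cdot\|_l$ be the norm it defines on coordinate vectors.

The element $\varpi/\pi=1-\pi u$ is a unit of $\Lambda'_l$, so $A_r(S)$ maps into $\Lambda'_l$. Therefore $\Pi$ and all $\gamma\in\Gamma$ have operator norm at most some $c_0\ge1$ independent of $l$.

Since $\xi=\pi^2u$, we have $A(S)[u]\cap{\rm Fil}^1=uA(S)[u]$. By iteration, the kernel of $\Lambda'_{l+1}\to\Lambda'_l$ is $u^lS^+$. So on ${\rm gr}^l=t^lS$, the norm $\|\cdot\|_{l+1}$ is a scalar multiple of the supremum norm, up to a factor at most $|\pi|^{-1}$.

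Let $l$ be so large that all $l+w_j>0$, and put $q_l=\prod_j|l+w_j|^{-1}$. For $z\in{\rm gr}^l(M\otimes B^+_{\rm dR}(S))=(M/\xi M)(l)$ we claim
$$\|z\|_{l+1}\le c_1q_l\sup_\gamma\|\gamma z-z\|_{l+1},\tag{6}$$
with $c_1$ independent of $l$. For a single graded piece this is Lemma 4.1, since $E_j$ is a summand of a free module. In general, bound the image of $z$ in the top quotient, lift it by a fixed $S$-linear splitting, subtract, and induct on the length of the filtration.

Now lift $x\bmod{\rm Fil}^l$ to a vector modulo ${\rm Fil}^{l+1}$ of the same norm, and apply $\Pi$. The result $y$ satisfies $\|y\|_{l+1}\le c_0\|x\|_l$. The element $z=x-y$ lies in ${\rm gr}^l$. Since $x$ is invariant, $\gamma z-z=y-\gamma y$. By (6),
$$\|x\|_{l+1}\le c_2\,q_l\,\|x\|_l,$$
with $c_2$ independent of $l$. As $|m!|\ge p^{-m}$, the partial products of the $q_l$ grow at most exponentially. Hence so does $\|x\|_l$, which proves the assertion. ∎

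## 5. Proof of Theorem A

We prove the following stronger statement.

**Theorem 5.1.** *Theorem A holds. Moreover, there is $h$ such that, for every $r$, the inclusions (5) hold for $\mathcal E^\dagger$ on some $U_\mu$ with $\mu<1$, compatibly with Frobenius.*

**Step 1: the connection on $E$ is overconvergent.** This is local on $\mathfrak X$ and on $U_k$ [Be, §2.2]. So assume that $\mathfrak X$ is affine, that $\mathfrak U$ is the locus where a function $g$ is invertible, and that $Y=U_{\mu_0}$ has étale coordinates coming from étale coordinates on $\mathfrak U$.

Embed $E(Y)$ as a summand of a free module, and let $|\cdot|_\mu$ be the supremum norm on $U_\mu$. For $e\in E(Y)$ and a multi-index $\nu$ of total degree $j$, put $e_\nu=\partial^\nu e/\nu!$.

The derivations are bounded, so $|e_\nu|_{\mu_0}\le c|\pi|^{-Rj}$ for some integer $R$. Since $\mathcal E$ is convergent, for each $\eta'<1$ we have $|e_\nu|_1\le c'\eta'^{-j}$. Lemma 3.2(a), applied after scaling, gives
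$$|e_\nu|_\mu\le c''(\eta'\mu^{NR})^{-j}.$$
Thus, for each $\eta<1$ and all $\mu$ near $1$, we have $|e_\nu|_\mu\eta^j\to0$ for a finite set of generators $e$. The same holds for functions, since the trivial connection is overconvergent. By the Leibniz rule it holds for all sections.

This is Berthelot's criterion [Be, 2.2.13; LS, §4.3]. So $E$ defines an overconvergent isocrystal $\mathcal E_K^\dagger$ over $K$ that extends $\mathcal E\otimes K$.

**Step 2: the periods overconverge.** Increase $h$ so that it bounds the pole orders of $\alpha$ and $\alpha^{-1}$ with respect to the $\mathbb B^+_{\rm dR}$-lattices on one fixed $U_\mu$. Fix $r$, and choose $\mu_0$ near $1$ such that $\mathcal E_K^\dagger(\mathbb B_{r+3,K})$ is defined on $U_{\mu_0}$.

Let $Y$ be a connected component of the part of $U_{\mu_0}$ in a chart, and take $S,\Gamma$ as in §4. Put
$$Q=\mathcal E^\dagger_K(\mathbb B_{r+3,K})(S),\qquad M=Q^\vee\otimes_{\mathbb Q_p} L(S)(-h).$$
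By (4), $t^h\alpha$ is a $\Gamma$-invariant element of $M\otimes B^+_{\rm dR}(S)$. We check the hypotheses of Proposition 4.2.

The action on $Q$ is given by the Taylor isomorphism, which is a matrix of functions on a fixed affinoid, evaluated at the points $(\sigma,\gamma\sigma)$. These values are bounded because $B_{r+3,K}(S)$ is uniform. The action on $L(S)$ preserves a lattice. So the action on $M$ is bounded.

Next, $Q/\xi Q=E(Y)\otimes S$. As $L$ is de Rham, $L(S)\otimes S$ has a Hodge–Tate filtration with graded pieces ${\rm gr}^jE(Y)\otimes S(-j)$; see [Sc, Proposition 7.9]. This gives the required filtration of $M/\xi M$.

So the coordinates of $t^h\alpha$ are convergent. Over $S_1$ they lie in $B_{r+3,K}(S_1)$, by (5). By Proposition 3.3 they lie in $B_{r,K}(S_\mu)$ for some $\mu<1$. The same argument applies to $t^h\alpha^{-1}$. There are finitely many $Y$. Hence on some $U_\mu$ the map $\alpha$ restricts to an isomorphism
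$$\beta\colon\mathcal E_K^\dagger(\mathbb B_{r,K})[1/t]\cong L\otimes\mathbb B_r[1/t]\otimes_{K_0}K,$$
and both $\beta$ and $\beta^{-1}$ have poles of order at most $h$.

**Step 3: descent to $K_0$, and Frobenius.**

*Claim.* Let $\mathcal G_1,\mathcal G_2$ be overconvergent isocrystals over $K_0$, and let $f$ be a morphism between their convergent restrictions. Suppose $f(\mathbb B_r)[1/t]$ extends from $U$ to a morphism $v$ on some $U_\mu$. Then $f$ is overconvergent, and it induces $v$ after increasing $\mu$.

To prove this, work over the rings $S_\mu$ and extend scalars to $B_{\rm dR}(S_\mu)$. We use the identity principle repeatedly, increasing $\mu$ each time.

The polar part of $v$ vanishes over $S_1$, so it vanishes. Reducing modulo ${\rm Fil}^1$ gives an element of $\mathcal Hom(G_1,G_2)\otimes S_\mu$, where $G_j$ is the realization of $\mathcal G_j\otimes K$. This element is $\Gamma$-invariant, since it is so over $S_1$. By [Sc, Corollary 6.19], $S_\mu^\Gamma=\mathcal O(Y\cap U_\mu)$. So the element is a map $G_1\to G_2$ on $Y\cap U_\mu$ extending $f\otimes K$.

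By the identity principle these maps glue and are horizontal. Thus $f\otimes K$ is overconvergent. Applying a $K_0$-linear retraction $K\to K_0$ to its realizations in charts shows that $f$ is overconvergent. It induces $v$ by (P2) and the identity principle. This proves the claim.

View $\mathcal E_K^\dagger$ as an isocrystal over $K_0$ by restriction of scalars. Its convergent restriction is $\mathcal E\otimes_{K_0}K$. Let ${\rm pr}\colon K\to K_0\subset K$ be a $K_0$-linear projector. The evaluation of $1\otimes{\rm pr}$ extends as $\beta^{-1}(1\otimes{\rm pr})\beta$. By the claim, this idempotent is overconvergent.

Let $\mathcal E^\dagger$ be its image. Then $\mathcal E^\dagger$ extends $\mathcal E$, we have $\mathcal E^\dagger\otimes K=\mathcal E_K^\dagger$, and $\beta$ gives (5) for $\mathcal E^\dagger$ on some $U_\mu$.

Finally, the Frobenius structure $F^*\mathcal E\cong\mathcal E$ evaluates to $\alpha^{-1}\circ\varphi^*\alpha$. This map and its inverse extend to some $U_\mu$, by (5) for $r$ and $pr$. By the claim, the Frobenius structure is overconvergent and compatible with $\alpha$ there. ∎

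## 6. Proof of Theorem B

Write $R\Gamma(Y,Y';\mathcal F)$ for the fibre of restriction from $Y$ to an open subset $Y'$. Put $\partial_\mu=\{|g|=\mu\}$. For any complex of sheaves $\mathcal F$, excision gives a natural map
$$R\Gamma(U_\mu,\partial_\mu;\mathcal F)\cong R\Gamma(X,\{|g|\le\mu\};\mathcal F)\to R\Gamma(X,\mathcal F).\tag{7}$$
Since $\{|g|\le\mu\}\subset\,]Z[$, the map $\iota$ factors through (7) for the de Rham complex ${\rm DR}(E)$.

Choose a finite cover by charts $P_a$. For a nonempty set $I$ of indices, let $P_I$ be the product chart, and let $X_I\subset X$ be the corresponding intersection. The group $H=H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)$ is computed by this Čech system, as the de Rham cohomology of strict neighbourhoods relative to the tubes of $Z$.

Fix $r$ and $\eta\in(\eta_r,1)$. Choose $\mu$ so near $1$ that:

- $\lambda:=\mu^r>\eta$;
- the realizations and Taylor isomorphisms of $\mathcal E^\dagger$ exist on all $P_I(\eta,\lambda)$;
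- Theorem 5.1 applies on $U_\mu$.

Choose $\lambda'\in[\mu^{1/r},1)$. Restriction maps $H$ to the relative Čech–de Rham cohomology of the pairs of affinoids
$$\big(P_I(\eta,\lambda),\ P_I(\eta,\lambda)\cap\{|g|\le\lambda'\}\big).\tag{8}$$

**A Poincaré lemma.** For $S$ over $U_\mu\cap X_I$ admitting a lift $\sigma$, put
$$\mathcal P_{I,r}(S)=\varinjlim_{\rho>\eta_r}B_r(S)\big\langle(T-\sigma(T))/\rho\big\rangle,$$
where $T$ denotes the coordinates of $P_I$. By (P5) this is independent of $\sigma$. We sheafify it. Termwise integration converges after decreasing $\rho$ slightly. So the de Rham complex ${\rm DR}(\mathcal P_{I,r})$ in the variables $T$ is a resolution of $\mathbb B_r$.

By (P5), the ring $\mathcal O(P_I(\eta,\lambda))$ maps to $\mathcal P_{I,r}(S)$. The Taylor isomorphism identifies the pullback of $\mathcal E^\dagger_{P_I}$ horizontally with $\sigma^*\mathcal E^\dagger_{P_I}\otimes\mathcal P_{I,r}(S)$. Composing with $\alpha$ gives the upper left arrow of the diagram
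$$\begin{array}{ccccc}
{\rm DR}(\mathcal E^\dagger_{P_I})\big(P_I(\eta,\lambda)\big)&\longrightarrow&t^{-h}L\otimes{\rm DR}(\mathcal P_{I,r})&\xleftarrow{\ \sim\ }&t^{-h}L\otimes\mathbb B_r\\
\downarrow&&\downarrow&&\downarrow\\
{\rm DR}(E)&\longrightarrow&L\otimes{\rm DR}(\mathcal O\mathbb B_{\rm dR})&\xleftarrow{\ \sim\ }&L\otimes\mathbb B_{\rm dR}
\end{array}\tag{9}$$
on $(U_\mu\cap X_I)_{C,\text{proét}}$. The upper left entry is regarded as a complex of constant sheaves.

The middle vertical arrow sends $T_j-\sigma(T_j)$ to $T_j\otimes1-1\otimes[T_j^\flat]\in{\rm Fil}^1\mathcal O\mathbb B^+_{\rm dR}$. The left square commutes because (4) is given by the same Taylor isomorphism. The diagram is functorial in $I$. Over $\partial_\mu$, by (P5), the upper left entry may be replaced by sections over the second affinoid of (8).

**The period map.** Take relative Čech cohomology of the top row, then apply (7) and (P3). We get a $K_0$-linear map
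$${\rm sp}_r\colon H\to H^i(U_{\mu,C},\partial_{\mu,C};t^{-h}L\otimes\mathbb B_r)\to V^i\otimes t^{-h}B_r.$$
The bottom row of (9) defines Scholze's de Rham comparison. So the composite of ${\rm sp}_r$ with the inclusion into $V^i\otimes B_{\rm dR}$ is $\iota|_H$.

By (P2), ${\rm sp}_r$ is therefore independent of $r$ and of all choices. We obtain
$${\rm sp}\colon H\to(V^i\otimes t^{-h}B)^{G_K}.$$

**Frobenius.** Choose $\eta,\mu,\lambda'$ suitable for both $pr$ and $r$. The map $F$ sends the pair (8) with $\lambda=\mu^r$ into the pair with $\lambda=\mu^{pr}$. Together with the Frobenius structure of $\mathcal E^\dagger$, it computes Frobenius on $H$.

The maps $\varphi$ and $T\mapsto T^p$ define $\mathcal P_{I,pr}\to\mathcal P_{I,r}$. We have $\sigma F^*=\varphi\sigma$, the Frobenius structure is horizontal, and $\alpha$ commutes with Frobenius by Theorem 5.1. Thus Frobenius maps the top row of (9) for $pr$ to the top row for $r$. Hence ${\rm sp}\circ\varphi=\varphi\circ{\rm sp}$.

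**Crystallinity.** The image $\Delta$ of ${\rm sp}$ lies in $D_{\rm dR}(V^i)$, so it is finite-dimensional over $K_0$. Frobenius is injective on $\Delta$, hence bijective. By Dieudonné–Manin, $W(\bar k)\otimes_W\Delta$ is spanned by vectors satisfying $\varphi^av=p^bv$ for various $a\ge1$ and $b$.

The coordinates of such a vector in a basis of $V^i$ have the form $t^{-h}x$, with $x\in B$ and $\varphi^ax=p^{b+ah}x$. By (P4) they lie in $B_{\rm cris}$. Hence $\Delta\subset(V^i\otimes B_{\rm cris})^{G_K}=D_{\rm cris}(V^i)$. The last assertion of the theorem follows from (2). ∎

## 7. Proof of Theorem C

Here $Z$ refers to the original model. The tube of the intersection of $Z$ with an affine open of $\mathfrak X$ is quasi-Stein. By Kiehl's Theorem B, coherent sheaves have no higher direct images under the specialization map $]Z[\,\to Z$. Grothendieck's vanishing theorem then gives
$$H^j(]Z[,\mathcal F)=0\qquad\text{for }\mathcal F\text{ coherent and }j>s.\tag{10}$$
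Since $s<n$, every irreducible component of $X$ meets $U$. So $X^\circ$ is dense, and $L$ is de Rham on $X^\circ$ by [LZ].

**Part 1 when $X^\circ=X$.** By (10), $H^i_{\rm dR}(]Z[,E)=0$ for $i>n+s$. By (2), the map $\iota$ is surjective for $i>n+s$ and bijective for $i>n+s+1$. By Theorem B it factors through the injection $K\otimes D_{\rm cris}(V^i)\to D_{\rm dR}(V^i)$. As $V^i$ is de Rham, all the assertions follow.

**Part 1 in general.** We may assume $X$ reduced. By [Te], choose a sequence of blow-ups $f\colon X'\to X$ that is an isomorphism over $X^\circ$, with $X'$ smooth and $D=X'\smallsetminus X^\circ$ a strict normal crossings divisor.

By [DLLZ, Theorem 3.2.7], $E$ extends to a vector bundle $\bar E$ with logarithmic connection, whose residues have eigenvalues in $\mathbb Q\cap[0,1)$. Put
$$\mathcal D_m=\bar E(-mD)\otimes\Omega^\bullet_{X'}(\log D).$$

We use the following results of Lan, Liu and Zhu [LLZ, §§2.3, 3]. They construct compactly supported versions of $\mathbb A_{\inf}$, $\mathbb B_{\rm dR}$ and $\mathcal O\mathbb B_{\rm dR}$ on the pro-Kummer étale site of $X'$, which restrict to the usual sheaves on $X^\circ$. They prove primitive comparison for $\mathbb T\otimes\mathbb A^c_{\inf}$, with $H^*_c(X^\circ_C,\mathbb T)$ in place of ordinary cohomology. Their Poincaré lemma then gives a filtered $G_K$-equivariant isomorphism
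$$H^i_c(X^\circ_C,L)\otimes B_{\rm dR}\cong H^i(X',\mathcal D_1)\otimes B_{\rm dR}.$$

For $\mu$ near $1$ we have $U_\mu\subset X^\circ$, so diagram (9) is unchanged. Apply (7) on $X'$ to $\mathbb T\otimes\mathbb A^c_{\inf}$, and take the completed base change to $B_r$. This gives
$$H^i(U_{\mu,C},\partial_{\mu,C};L\otimes\mathbb B_r)\to H^i_c(X^\circ_C,L)\otimes B_r.$$
By naturality of (7), this is compatible with the corresponding maps for the de Rham sheaves. So §6 applies, and shows that the natural map
$$K\otimes H^i_{{\rm rig},c}(U_k,\mathcal E^\dagger)=H^i(X',\Theta;\mathcal D_1)\to H^i(X',\mathcal D_1),\qquad\Theta=f^{-1}(]Z[),$$
comes from a Frobenius-equivariant map to $D_{\rm cris}(H^i_c(X^\circ_C,L))$. It remains to prove that $H^i(\Theta,\mathcal D_1)=0$ for $i>n+s$.

The inclusions $\mathcal D_m\to\mathcal D_1$ are quasi-isomorphisms for $m\ge1$. To see this, twist by one component $\{z=0\}$ of $D$ at a time. On each successive quotient, Cartan's formula for $z\,\partial/\partial z$ makes the residue locally homotopic to zero. The residue is invertible, since its eigenvalues are at least $1$. So the quotient is acyclic.

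Let $\mathcal I$ be the ideal of $X\smallsetminus X^\circ$, and let $\mathcal F$ be a vector bundle on $X'$. For $q>0$, the module $\bigoplus_mR^qf_*(\mathcal I^m\mathcal F)$ is finitely generated over the Rees algebra of $\mathcal I$, by EGA III 3.3.2 and GAGA over affinoids. Each summand is killed by a power of $\mathcal I$. So the inverse system $R^qf_*(\mathcal I^m\mathcal F)$ is pro-zero. By cofinality, so is $R^qf_*\mathcal F(-mD)$. (This is Deligne's argument from the appendix to Hartshorne's *Residues and Duality*.)

By (10) and the Leray spectral sequence, $H^j(\Theta,\mathcal F(-mD))$ is pro-zero for $j>s$. Hence $H^i(\Theta,\mathcal D_m)$ is pro-zero for $i>n+s$. This system is constant, so it is zero.

**Part 2.** Apply part 1 to $L^\vee(n)$ in degree $2n-i$, and take duals. We use étale Poincaré duality [LLZ, §4],
$$H^i(X^\circ_C,L)\cong H^{2n-i}_c(X^\circ_C,L^\vee(n))^\vee,$$
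and rigid Poincaré duality [Ke06],
$$H^i_{\rm rig}(U_k,\mathcal E^\dagger)\cong H^{2n-i}_{{\rm rig},c}(U_k,\mathcal E^{\dagger\vee}(n))^\vee.$$
The first is $G_K$-equivariant and the second is Frobenius-equivariant. ∎

## 8. Families and sharpness

**Corollary D.** *Let $f\colon\mathfrak X\to\mathfrak Y$ be a proper morphism of models, with $\mathfrak Y$ smooth and $f_\eta$ smooth of pure relative dimension $n$. Suppose $f$ is smooth on an open $\mathfrak U$ whose complement has fibres of dimension at most $s<n$ over $\mathfrak Y_k$. If $L$ is a local system on $X$ that is crystalline on $U$, then $R^if_{\eta*}L$ is crystalline for $i<n-s$ and for $i>n+s$.*

*Proof.* The sheaf $R^if_{\eta*}L$ is a local system whose fibres are the cohomology groups of the fibres [SW, Theorem 10.5.1]. A classical point $y$ extends to an $\mathcal O_{K(y)}$-point of $\mathfrak Y$. Apply Theorem C to the flat part of the fibre of $\mathfrak X$ over this point. It shows that $R^if_{\eta*}L$ is crystalline at $y$. A local system on the generic fibre of a smooth model that is crystalline at every classical point is crystalline [GY, Theorem 1.1]. ∎

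**The crystallinity bounds cannot be improved in general.** Let $p$ be odd and let $m\ge2$ be even. Consider the regular quadric
$$\mathcal Q\colon\quad\pi x_0^2+x_1^2+\cdots+x_{m+1}^2=0\quad\text{in }\mathbb P^{m+1}_{\mathcal O_K}.$$
It is smooth outside one point. The primitive part of $H^m(\mathcal Q_C,\mathbb Q_p)$ is $\mathbb Q_p(-m/2)$ twisted by the discriminant character, which corresponds to $K(\sqrt{\pm\pi})$. This character is ramified, so $H^m$ is not crystalline.

The regular projective model $\mathcal Q\times\mathbb P^s$ has $n=m+s$ and $\dim Z=s$. By the Künneth formula, neither $H^{n-s}$ nor $H^{n+s}$ is crystalline.

**The bijectivity bound cannot be improved in general either.** Take a smooth proper geometrically connected curve and a model with reducible nodal special fibre. Let $\mathfrak U$ be the smooth locus, so that $n=1$ and $s=0$. Then $H^2_{{\rm rig},c}(U_k)$ has dimension at least $2$, while $H^2(X_C,\mathbb Q_p)$ has dimension $1$. So ${\rm sp}$ is not injective in degree $n+s+1$.
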